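\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\textsc{A quartic lower bound and a polynomial upper bound for the number of critical periods}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\narrower\small\noindent{\bf Abstract\ \ }
We construct reversible planar polynomial systems of degree at most $n$ with a global center and at least $2\lfloor n/180\rfloor^4-1$ critical periods. The previous lower bounds are quadratic in $n$. Our systems are polynomial multiples of Hamiltonian systems. For all systems of this kind, and in particular for all Hamiltonian ones, we prove that a period annulus contains at most $Cn^8$ critical periods. The same argument bounds the number of zeros of an Abelian integral along a family of ovals by $Cn^8$.\par}

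\section{Introduction}

A period annulus of a planar differential system is an open annulus filled with periodic orbits. When these orbits are labelled by a transversal parameter $h$, their minimal periods form the period function $T(h)$. The local maxima and minima of a nonconstant period function are its critical periods. We study how fast their number can grow with the degree $n$ of a polynomial system. Two groups of earlier results are relevant.\\[1ex]
\noindent$\bullet$ {\bf Critical periods.} The known lower bounds are:\\[1ex]
\indent$\bullet$ linear in $n$, see \cite{CJ,CGS};\\[1ex]
\indent$\bullet$ $n^2/4+O(n)$, by Gasull, Liu and Yang \cite{GLY};\\[1ex]
\indent$\bullet$ $n^2/2+n-5/2$ for odd $n$ and $n^2/2-2$ for even $n$, by Cen \cite{Cen};\\[1ex]
\indent$\bullet$ $n^2-2$ for odd $n$ and $n^2-2n-1$ for even $n$, by De Maesschalck and Torregrosa \cite{DT1}.\\[1ex]
The last two use Hamiltonian systems close to systems with many cusps; see \cite{DT2} for a slow-fast approach. We know of no lower bound that grows faster than $n^2$.\\[1ex]
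\noindent$\bullet$ {\bf Limit cycles and Abelian integrals.} Lundberg \cite{Lu} recently constructed systems of degree at most $n$ with $\lfloor n/12\rfloor^4$ nested limit cycles. In the other direction, Binyamini, Novikov and Yakovenko \cite{BNY} bounded the number of zeros of Abelian integrals by $2^{2^{\mathrm{Poly}(n)}}$. We know of no earlier polynomial bound for this number.

\medskip
We work with the systems
\begin{equation}\label{S}
\dot x=R\,H_y,\qquad \dot y=-R\,H_x,\qquad R,H\in\R[x,y],
\end{equation}
of degree $\deg R+\deg H-1$. For $R=1$ they are Hamiltonian, so the class contains the examples of \cite{Cen,DT1} and all polynomial potential systems. We prove the following two results.

\begin{theorem}\label{T1}
For every $n\ge360$ there is a system \eqref{S} of degree at most $n$ that is reversible with respect to the $y$-axis, has a global center at the origin, and has at least $2\lfloor n/180\rfloor^4-1$ critical periods.
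\end{theorem}

\begin{theorem}\label{T2}
There is an absolute constant $C$ such that, on any period annulus of any system \eqref{S} of degree at most $n$, either $T$ is constant or $T'$ has at most $Cn^8$ zeros.
\end{theorem}

Theorem \ref{T1} raises the exponent in \cite{Cen,DT1} from $2$ to $4$. The constant is not optimized, and the gain is for large degrees: the bound exceeds $n^2$ when $n\ge25000$. The theorem answers both questions posed in \cite{Cen}, which ask whether reversible systems give a better bound and whether the order $n^2\ln n$ can be reached with several nests (see also \cite{GLY,Ga}). One nest is enough. Theorem \ref{T2} shows that in the class \eqref{S} the growth is polynomial. Its proof also gives a polynomial bound in the infinitesimal Hilbert sixteenth problem, see Corollary \ref{Abel}.

The proof of Theorem \ref{T1} uses two ideas of Lundberg \cite{Lu}. The first is to evaluate a high power, by residues, at a root that a Blaschke product swings back and forth. The second is to lower the degree near the curve $y=x^m$. His Melnikov integrand has a free numerator, and its oscillation comes from an exact cancellation. A period is the integral of the positive function $1/R$, so it has no such numerator, and a small perturbation of $R$ is normally hidden by the variation of the unperturbed period. Our contribution is to remove this obstacle. We arrange that the denominator has positive coefficients as a polynomial in $h$, and we divide each orbit into parts whose unperturbed passage times add up, in the limit, to a constant. One of these parts slows the flow near a curve, as in \cite{DT2}.

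For Theorem \ref{T2} we regard $T$ as a period of a pencil of plane curves and study the Wronskians of all its periods. Wronskians were used for related purposes in \cite{Ma,IY}. The new point is to measure them with the Hodge norm. Their logarithms then become, up to small errors, potentials of measures of polynomial mass. This controls every period on discs away from the singular values. The remaining long annuli are treated by Petrov's method \cite{Pe}, in the form used in \cite{RY,BNY}.

The two exponents do not match, and we do not determine the true order of growth. Also, our examples are not Hamiltonian, and Theorem \ref{T2} says nothing about centers outside the class \eqref{S}. Two problems therefore remain.

\medskip
\noindent{\bf Question 1.} Can the exponent $8$ in Theorem \ref{T2} be replaced by $4$?

\medskip
\noindent{\bf Question 2.} Can the number of critical periods of Hamiltonian systems grow faster than $n^2$?

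\medskip
Section \ref{sec:low} constructs the systems of Theorem \ref{T1}. Section \ref{sec:up} proves Theorem \ref{T2} and ends with the application to Abelian integrals.

\section{Proof of Theorem \ref{T1}}\label{sec:low}

We first build an oscillating integral, then realize it as a sum of passage times, and finally lower the degree. Fix an integer $t\ge2$ and put
\[
D=t^2,\qquad k=6t^2,\qquad M=2t^4 .
\]
We say that a function \emph{alternates} at an increasing sequence of points if it takes nonzero values of alternating signs there. This property survives pointwise approximation.

For $a>1$ and $h\ge0$ define
\[
p(s)=\prod_{j=1}^D(s+a^j),\qquad p^*(s)=\prod_{j=1}^D(s-a^j),\qquad p_\pm=3p\pm2\ii p^*,
\]
\[
q(s,h)=(s^2-1)p_+(s)-h\,p_-(s).
\]
For $\re s\ge0$ we have $p\ne0$ and $|p^*|\le|p|$, with equality on the imaginary axis. Hence $p_\pm\neq0$ and $1/5\le|p_-/p_+|\le5$ there. For real $X$,
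\begin{equation}\label{Q}
Q(X,h):=|q(\ii X,h)|^2=r_0(X)+r_1(X)h+r_2(X)h^2,
\end{equation}
where
\[
r_0=(1+X^2)^2|p_+(\ii X)|^2,\qquad r_1=10(1+X^2)|p(\ii X)|^2,\qquad r_2=|p_-(\ii X)|^2 .
\]
These polynomials have degrees $2D+4$, $2D+2$ and $2D$, and \emph{all three are positive on} $\R$. The next result is a variant of \cite[Lemmas 4 and 5]{Lu}, designed to have this positivity.

\begin{proposition}\label{swing}
For every $h\ge0$, the polynomial $q(\cdot,h)$ has exactly one zero $\zeta(h)$ in $\re s>0$, counted with multiplicity. If $a$ is large enough, then
\[
\psi(h)=\re\big[(1+\zeta(h))^{-k}\big]
\]
alternates at some points $1<h_0<h_1<\dots<h_M$.
\end{proposition}

\begin{proof}
For $h=0$ the only such zero is $s=1$. The leading coefficient of $q(\cdot,h)$ does not depend on $h$, and by \eqref{Q} no zero lies on the imaginary axis. This gives the first assertion and the continuity of $\zeta$.

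Take $h=a^{2j+1}$ with $0\le j\le D$, and let $a\to\infty$. Since $\zeta^2=1+h\,p_-(\zeta)/p_+(\zeta)$, the modulus of $\zeta$ is comparable to $a^{j+1/2}$. So the first $j$ factors of $p^*(\zeta)/p(\zeta)$ tend to $1$ and the others tend to $-1$. With $\sigma=(-1)^{D-j}$ we get
\[
\frac{\zeta^2}{h}\to\frac{3-2\ii\sigma}{3+2\ii\sigma},\qquad\text{and hence}\qquad \arg(1+\zeta)\to-\sigma\arctan\frac23 .
\]
Now $\arctan(2/3)>\pi/6$. Therefore, for large $a$, the continuous function $k\arg(1+\zeta(h))$ crosses the whole of $[-t^2\pi,t^2\pi]$ on each of the $D$ intervals $[a^{2j-1},a^{2j+1}]$, $1\le j\le D$. Each crossing gives $2t^2$ sign changes of $\psi$, and $2t^2D=M$.
\end{proof}

Fix such an $a$ and such points $h_i$. Define real polynomials $n_j(X)$, of degree at most $k+2D+3$, by
\[
\re\Big[(1-\ii X)^k\,q_s(\ii X,h)\,\overline{q(\ii X,h)}\Big]=n_0+n_1h+n_2h^2 .
\]
The residue theorem for $(1+s)^{-k}q_s/q$ in the right half-plane gives
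\begin{equation}\label{res}
\int_\R\frac{n_0+n_1h+n_2h^2}{(1+X^2)^k\,Q(X,h)}\dd X=-2\pi\psi(h).
\end{equation}
The main step is to reproduce this oscillation with integrands that are positive and have numerator $1$.

\begin{proposition}\label{four}
There are real polynomials $R_0,\dots,R_3$ in $(X,h)$ and a constant $K$ with the following properties.\\[1ex]
(i) Each $R_j(X,u^2)$ is a sum of two squares of real polynomials of degree at most $21t^2+14$ in $X$ and at most $4$ in $u$.\\
(ii) For each $h\ge1$, the quotient $R_j(X,h)/(1+X^2)$ has a positive lower bound on $\R$.\\
(iii) The function $\displaystyle\sum_{j=0}^3\int_\R\frac{\dd X}{R_j(X,h)}-K$ alternates at $h_0,\dots,h_M$.
\end{proposition}

\begin{proof}
For $j=0,1,2$ put $e_j=r_0r_1r_2/r_j$ and
\[
R_j=h^{2-j}\,Q(X,h)\,c_j(X),\qquad c_j=(1+X^2)^k\,e_j\,\big(1-\varepsilon e_jn_j+\varepsilon^2e_j^2n_j^2\big).
\]
We have $\deg e_j\le4D+6$. So $c_j$ is a positive polynomial of degree at most $4k+16D+24$, and it equals $|\tilde c_j|^2$ for a complex polynomial $\tilde c_j$ of half its degree. Thus
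\[
R_j(X,u^2)=|u^{2-j}q(\ii X,u^2)\tilde c_j(X)|^2 .
\]
Since $2k+9D+14=21t^2+14$, this gives (i). Property (ii) is clear.

For $\varepsilon=0$, formula \eqref{Q} makes the factor $Q$ cancel:
\[
\sum_{j=0}^2\frac1{R_j}=\frac{r_0+r_1h+r_2h^2}{h^2Q\,(1+X^2)^kr_0r_1r_2}=\frac1{h^2(1+X^2)^kr_0r_1r_2}.
\]
The integral of this function over $\R$ is $c/h^2$, with a constant $c>0$. The derivative of $1/R_j$ with respect to $\varepsilon$ at $\varepsilon=0$ is $n_jh^j/(h^2(1+X^2)^kQ)$, which is integrable in $X$. Since $|(1-w+w^2)^{-1}-1|\le2|w|$ for real $w$, dominated convergence and \eqref{res} give, for each $h\ge1$,
\[
\sum_{j=0}^2\int_\R\frac{\dd X}{R_j}=\frac{c}{h^2}-\frac{2\pi\varepsilon}{h^2}\psi(h)+o(\varepsilon).
\]
Fix $\varepsilon>0$ so small that the left side minus $c/h^2$ alternates at the points $h_i$.

It remains to cancel $c/h^2$. Put $K=2c$ and $E=Kh^2-c$, which is positive for $h\ge1$. For $\nu>0$ let
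\[
R_3=\frac\pi\nu\Big[(EX-1)^2+\nu^2h^4X^4\Big].
\]
This polynomial satisfies (i) and (ii). The substitution $EX-1=\nu Y$ and dominated convergence give, as $\nu\to0$,
\[
\int_\R\frac{\dd X}{R_3}=\frac1{\pi E}\int_\R\frac{\dd Y}{Y^2+h^4E^{-4}(1+\nu Y)^4}\longrightarrow\frac E{h^2}=K-\frac c{h^2}.
\]
So (iii) holds for small $\nu$.
\end{proof}

Next we place the four integrals at different points of a circle.

\begin{proposition}\label{circle}
There are a polynomial $\widetilde R(x,v)$, radii $0<\varrho_0<\dots<\varrho_M$ and a constant $K'$ with the following properties.\\[1ex]
(i) $\widetilde R=\sum_{l=1}^8S_l^2$, where each real polynomial $S_l$ is even in $x$ and has degree at most $168t^2+126$ in $x$ and at most $8$ in $v$.\\
(ii) $\widetilde R>0$ on the circles of radii $\varrho_i$, and $\displaystyle\int_0^{2\pi}\frac{\dd\theta}{\widetilde R(\varrho\cos\theta,\varrho\sin\theta)}-K'$ alternates at $\varrho_0,\dots,\varrho_M$.
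\end{proposition}

\begin{proof}
For $j=0,\dots,3$ let $\xi_j=(j+1)/5$. Put $\tau(\xi)=\prod_j(\xi-\xi_j)$ and $\sigma_j(\xi)=\lambda_j\tau(\xi)/(\xi-\xi_j)$, where $\lambda_j>0$ is determined by
\begin{equation}\label{norm}
\sigma_j(\xi_j)^2\,|\tau'(\xi_j)|\sqrt{\xi_j(1-\xi_j)}=2 .
\end{equation}
For $\delta>0$ define
\[
\widetilde R(x,v)=\sum_{j=0}^3\sigma_j(x^2)^2\,R_j\Big(\frac{\tau(x^2)}\delta,\ \Big(\frac{x^2+v^2-1}\delta\Big)^2\Big).
\]
Since $8(21t^2+14)+8+6=168t^2+126$, Proposition \ref{four}(i) gives (i).

Fix $h\ge1$ and consider the circle of radius $\varrho=(1+\delta\sqrt h)^{1/2}$. On it the second argument of $R_j$ equals $h$. With $\xi=x^2$,
\[
\int_0^{2\pi}\frac{\dd\theta}{\widetilde R}=\int_0^{\varrho^2}\frac{2\dd\xi}{\sqrt{\xi(\varrho^2-\xi)}\ \sum_j\sigma_j(\xi)^2R_j(\tau(\xi)/\delta,h)}.
\]
The $\sigma_j$ have no common zero. By Proposition \ref{four}(ii), the sum in the denominator is therefore at least a positive constant times $1+\tau(\xi)^2/\delta^2$. So the complement of fixed small neighbourhoods of the $\xi_j$ contributes $O(\delta^2)$. Near $\xi_j$ we substitute $X=\tau(\xi)/\delta$. Using $\sigma_l(\xi_j)=0$ for $l\ne j$, \eqref{norm} and dominated convergence, we obtain
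\[
\lim_{\delta\to0}\frac1\delta\int_0^{2\pi}\frac{\dd\theta}{\widetilde R}=\sum_{j=0}^3\int_\R\frac{\dd X}{R_j(X,h)}.
\]
Hence (ii) holds for small $\delta$, with $\varrho_i=(1+\delta\sqrt{h_i})^{1/2}$ and $K'=\delta K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We use the shear of \cite[Lemma 6]{Lu}. Take $t=\lfloor n/180\rfloor\ge2$ and $m=4t$. For $\eta>0$ put
\[
v=\frac{y-x^m}{\eta},\qquad H=\frac\eta2(x^2+v^2).
\]
In each $S_l$ replace every monomial $x^{im+b}v^j$, $0\le b<m$, by $x^by^iv^j$. Let $S_l^\sharp$ be the result, regarded as a polynomial in $(x,y)$, and put
\[
R=\eta+\sum_{l=1}^8(S_l^\sharp)^2 .
\]
We have
\[
\deg S_l^\sharp\le\frac{168t^2+126}{m}+(m-1)+8m,\qquad \deg H=2m .
\]
So system \eqref{S} has degree at most $164t-3+63/t\le180t\le n$. Since $m$ is even, $R$ and $H$ are even in $x$, and the system is invariant under $x\mapsto-x$ together with time reversal.

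In the global coordinates $(x,v)$ the system reads $\dot x=Rv$, $\dot v=-Rx$, with $R>0$ everywhere. Thus the origin is a global center, and the orbit $x^2+v^2=\varrho^2$ has period $T(\varrho)=\int_0^{2\pi}\dd\theta/R$.

As $\eta\to0$, we have $R(x,x^m+\eta v)\to\widetilde R(x,v)$ uniformly on bounded sets. By Proposition \ref{circle}, for small $\eta$ the function $T-K'$ alternates at $\varrho_0,\dots,\varrho_M$. For $0<i<M$, it therefore has in $(\varrho_{i-1},\varrho_{i+1})$ a positive local maximum or a negative local minimum, according to its sign at $\varrho_i$. These $M-1=2t^4-1$ extrema are distinct.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{sec:up}

In this section $C$ denotes positive absolute constants, which may change from line to line. We write $\alpha\asymp\beta$ if $1/C\le\alpha/\beta\le C$, and $D(a,r)$ for an open disc. We prove a more general statement.

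\begin{theorem}\label{gen}
Let $d\ge3$, and let $A,B,P$ be real polynomials with $\deg A,\deg B\le d$ and $\deg P\le d-3$. For $h$ in an open interval, let $\Gamma_h\subset\{A/B=h\}$ be a continuous family of ovals on which neither $B$ nor the gradient of $A/B$ vanishes. Then either
\[
I(h)=\oint_{\Gamma_h}\frac{P\dd x}{A_y-hB_y}
\]
is constant, or $I'$ has at most $Cd^8$ zeros.
\end{theorem}

Where its denominator vanishes, the form is read as $-P\dd y/(A_x-hB_x)$. Besides classical facts on pencils of curves and subharmonic functions, we use two results.

\begin{theorem}[Landau; see {\cite[\S3.9]{Ti}}]\label{Landau}
Let $\varphi$ be holomorphic on $|z-z_1|\le r$ and satisfy $|\varphi|\le e^L|\varphi(z_1)|$ there, where $\varphi(z_1)\ne0$ and $L\ge1$. Let $\zeta$ run over its zeros in $|z-z_1|\le r/2$, with multiplicity. Then there are at most $CL$ of them, and
\[
\Big|\frac{\varphi'(z)}{\varphi(z)}-\sum_\zeta\frac1{z-\zeta}\Big|\le\frac{CL}r\qquad\text{for }|z-z_1|\le\frac r4 .
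\]
\end{theorem}

\begin{theorem}[Dimitrov \cite{Di}; see also \cite{MS}]\label{Dim}
A nonzero algebraic integer of degree at most $N$ that is not a root of unity has a conjugate of modulus at least $2^{1/(4N)}$.
\end{theorem}

We begin with a reduction. If $I$ is not constant and $I'$ has $L$ zeros, then $I''$ changes sign at least $L-1$ times on a compact interval $J$. The ovals and these sign changes persist under a small change of $A$ and $B$ among real polynomials of degree at most $d$. So it is enough to bound the number of zeros of $I''\not\equiv0$ on $J$ for generic $A$ and $B$.

We may thus assume that the projective curves $\mathcal C_z=\{A-zB=0\}$ of degree $d$ form a Lefschetz pencil, with $\mathcal C_\infty=\{B=0\}$ smooth. The set $\Sigma\subset\C$ of singular values has $3(d-1)^2$ elements and is invariant under conjugation, and each singular curve has a single node. The smooth curves have genus $g=(d-1)(d-2)/2$, and the form $\omega_z=P\dd x/(A_y-zB_y)$ is holomorphic on them. Put
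\[
N=3d^2,\qquad U=\C\setminus\Sigma,\qquad\delta(z)=\operatorname{dist}(z,\Sigma),
\]
so that $|\Sigma|\le N$ and $2g\le N$. Let $\rho|\mathrm dz|$ be the hyperbolic metric of curvature $-1$ on $U$, and let $\ell$ be the corresponding distance on the universal cover $\widetilde U$. By the Schwarz lemma, $\rho\le2/\delta$.

Over $\widetilde U$ we identify all the spaces $H^1(\mathcal C_z,\C)$ with one space $\mathcal H$. It carries the Hodge norms
\[
\|\alpha\|_z^2=\int_{\mathcal C_z}\alpha\wedge*\bar\alpha,
\]
computed on harmonic representatives. The induced Hermitian norms on the dual space and on $\Lambda^k\mathcal H$ are denoted in the same way. The following fact is well known, and we include its proof.

\begin{proposition}\label{Hodge}
For $z,w\in\widetilde U$ and $\alpha\in\Lambda^k\mathcal H$, we have $\|\alpha\|_z\le e^{k\ell(z,w)/2}\|\alpha\|_w$.
\end{proposition}

\begin{proof}
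It suffices to prove the corresponding estimate for a nonzero real homology class $a_1$. Complete it to a real symplectic basis $a_1,\dots,a_g,b_1,\dots,b_g$. Let $\omega_1,\dots,\omega_g$ be the holomorphic forms normalized by their $a$-periods, and let $Y(z)>0$ be the imaginary part of the matrix of their $b$-periods. By Riemann's bilinear relations, the form $\re\sum c_j\omega_j$ has squared norm $c^{T}Y\bar c$. Its period over $a_1$ is $\re c_1$. Hence $\|a_1\|_z^2=(Y(z)^{-1})_{11}$.

For each nonzero real vector $c$, the function $c^TYc$ is positive and harmonic on $\widetilde U$. Harnack's inequality gives $Y(w)\le e^{\ell(z,w)}Y(z)$, and so $Y(z)^{-1}\le e^{\ell(z,w)}Y(w)^{-1}$.
\end{proof}

Let $f:\widetilde U\to\mathcal H$ be the second derivative, with respect to $z$, of the class of $\omega_z$. Let $V$ be the space of the functions $\langle\gamma,f\rangle$, where $\gamma$ is a complex homology class. On each component of $J\setminus\Sigma$, the function $I''$ is a branch of a nonzero element of $V$. The span of the values of $f$ has dimension $p=\dim V\le N$, and
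\[
W_k=f\wedge f'\wedge\dots\wedge f^{(k-1)}\not\equiv0\qquad(1\le k\le p).
\]

\begin{proposition}\label{pot}
For $1\le k\le p$ there is a subharmonic function $v_k$ on $\C$, with $v_k(z)\le5kN\log|z|+O(1)$ at infinity, such that on every disc $D(a,\delta(a)/2)$
\begin{equation}\label{rep}
\log\|W_k(z)\|_a=v_k(z)-5k\sum_{s\in\Sigma}\log|z-s|+c_{k,a}+E_{k,a}(z),\qquad|E_{k,a}|\le Ck,
\end{equation}
where $c_{k,a}$ is a constant.
\end{proposition}

\begin{proof}
Define
\[
u_k(z)=\sup_{w\in\widetilde U}\big\{\log\|W_k(z)\|_w-k\log\cosh\ell(z,w)\big\}.
\]
This function is invariant under deck transformations, so it is defined on $U$. By Proposition \ref{Hodge},
\begin{equation}\label{uk}
\log\|W_k(z)\|_z\le u_k(z)\le\log\|W_k(z)\|_z+k,
\end{equation}
and the supremum may be restricted to $\ell(z,w)\le2$. In particular $u_k$ is upper semicontinuous. For fixed $w$, the function $\log\|W_k(z)\|_w$ is subharmonic in $z$, and
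\[
\Delta\log\cosh\ell(\cdot,w)=(1+\cosh^{-2}\ell)\rho^2\le2\rho^2=2\Delta\log\rho .
\]
Hence
\[
v_k=u_k+2k\log\rho+5k\sum_{s\in\Sigma}\log|z-s|
\]
is subharmonic on $U$.

Let $s\in\Sigma$. By Picard--Lefschetz theory \cite{AGV}, every period of $\omega_z$ has the form $\alpha(z)+\beta(z)\log(z-s)$, with $\alpha$ and $\beta$ holomorphic at $s$. Moreover $\beta=0$ for cycles whose intersection number with the vanishing cycle is zero. So there is a basis of cycles in which at most one period contains a logarithm. The coordinates of $W_k$ are then determinants with at most one singular column, and they are $O(|z-s|^{-k-1})$ for $|\arg(z-s)|\le\pi$.

In this sector the distance $\ell$ from $z$ to a fixed point is at most $2\log(1/|z-s|)+O(1)$, because $\rho\le2/\delta$. Proposition \ref{Hodge} gives $\|W_k(z)\|_z=O(|z-s|^{-3k})$. Therefore $v_k$ is bounded above near $s$, and it extends subharmonically across $s$.

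Near $\infty$ the periods are holomorphic and the curves are smooth, so $\|W_k(z)\|_z$ is bounded. This gives the growth estimate.

Finally, on $D(a,\delta(a)/2)$ we have $\ell(a,z)\le\log3$, and the oscillation of $\log\rho$ is at most $C$. Indeed, $\rho=2|\chi'|/(1-|\chi|^2)$, where $\chi$ is a univalent inverse branch of the covering map on $D(a,\delta(a))$ with $\chi(a)=0$, and the Schwarz lemma and Koebe's distortion theorem apply to $\chi$. Now \eqref{rep} follows from \eqref{uk} and Proposition \ref{Hodge}.
\end{proof}

Let $\mu_k=\Delta v_k/(2\pi)$ and $\mu=\sum_k\mu_k$. The logarithmic growth of $v_k$ implies
\begin{equation}\label{mass}
\mu_k(\C)\le5kN,\qquad\mu(\C)\le5N^3,\qquad v_k(z)-v_k(z_1)=\int\log\frac{|z-w|}{|z_1-w|}\dd\mu_k(w),
\end{equation}
where the last formula holds whenever $v_k(z_1)$ is finite. The measure $\mu$ controls all elements of $V$ at once.

\begin{proposition}\label{disc}
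Let $a\in U$ and $\Lambda=N^2+\mu(D(a,\delta(a)/2))$. Every branch $\varphi$ of a nonzero element of $V$ has at most $C\Lambda$ zeros in the closed disc $|z-a|\le\delta(a)/100$. Its argument changes by at most $C\Lambda$ along any circular arc in this disc that avoids these zeros.
\end{proposition}

\begin{proof}
After an affine change of $z$, we may assume that $a=0$ and $\delta(a)=100$. Put
\[
G_k(z_1)=\int\log^+\frac{48}{|z_1-w|}\dd\mu_k(w).
\]
By averaging over the unit disc, we find $z_1$ with $|z_1|<1$, $W_p(z_1)\ne0$ and $\sum_kG_k(z_1)\le C\Lambda$.

Apply the Gram--Schmidt process for $\|\cdot\|_0$ to $f(z_1),\dots,f^{(p-1)}(z_1)$. The coordinates $f_1,\dots,f_p$ of $f$ in the resulting orthonormal system form a basis of $V$. The Wronskian $w_k$ of $f_1,\dots,f_k$ is a coordinate of $W_k$. Hence $|w_k|\le\|W_k\|_0$, with equality at $z_1$.

The sum over $\Sigma$ in \eqref{rep} is harmonic on $D(0,50)$, and its oscillation there is at most $N\log3$. So \eqref{rep} and \eqref{mass} show that, on the circle $|z-z_1|=48$, the function $\log|w_k(z)/w_k(z_1)|$ has
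\[
\text{mean value at most }G_k(z_1)+Ck\qquad\text{and}\qquad\text{maximum at most }G_k(z_1)+CkN .
\]
Let $Z$ be the list of the zeros of all the $w_k$ in $|z-z_1|\le24$, with multiplicity. The first bound and Jensen's formula give $|Z|\le C\Lambda$. The second bound and Theorem \ref{Landau} give, for all $k$,
\[
\Big|\frac{w_k'(z)}{w_k(z)}\Big|\le\beta(z):=C\Lambda+\sum_{\zeta\in Z}\frac1{|z-\zeta|}\qquad(|z|\le10).
\]

Put $w_0=1$ and $b_k=w_k'/w_k-w_{k-1}'/w_{k-1}$, so that $|b_k|\le2\beta$. Define
\begin{equation}\label{sys}
\varphi_1=\varphi,\qquad\varphi_{k+1}=\varphi_k'-b_k\varphi_k\qquad(1\le k\le p).
\end{equation}
By induction, $\varphi_{k+1}$ is the Wronskian of $f_1,\dots,f_k,\varphi$ divided by $w_k$. Thus $\varphi_{p+1}=0$, and \eqref{sys} is a linear differential system for $(\varphi_1,\dots,\varphi_p)$.

The area integral of $\beta$ over $|z|\le10$ is at most $C\Lambda$. By Fubini's theorem there are a circle $|z|=\varrho\in[9,10]$ and a horizontal chord of it, at a height in $[0,1/4]$, along both of which $\int\beta\,|\mathrm dz|\le C\Lambda$. Since $|Z|\le C\Lambda$, the chord contains a point $z_0$ with $|z_0|\le1/2$ whose distance from $Z$ is at least $2\epsilon$, where $\epsilon=1/(C\Lambda)\le1/4$.

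On $D(z_0,\epsilon)$ we have $\beta\le C\Lambda^2$. Apply Cauchy's estimate in \eqref{sys} repeatedly, reducing the radius by $\epsilon/p$ each time. Since $p\le\sqrt\Lambda$, we obtain
\[
\max_k|\varphi_k(z_0)|\le(C\Lambda^2)^p\max_{|z|\le1}|\varphi|\le e^{C\Lambda}\max_{|z|\le1}|\varphi| .
\]
Gronwall's inequality for \eqref{sys}, along the chord and then along the circle, now gives
\[
\max_{|z|\le9}|\varphi|\le e^{C\Lambda}\max_{|z|\le1}|\varphi| .
\]
Apply Theorem \ref{Landau} with $r=8$ at a point where the last maximum is attained. This bounds the number of zeros. It also bounds the change of argument, because $\arg(z-\zeta)$ changes by at most $2\pi$ along a circular arc.
\end{proof}

A long annulus cannot be covered by few such discs, so it needs a separate estimate.

\begin{proposition}\label{ann}
Let $c\in\R$ and $0<r_1<r_2$, with $\log(r_2/r_1)\ge60N$. Suppose that $\Sigma$ meets $D(c,r_1/10)$ but does not meet $\{r_1/10\le|z-c|\le10r_2\}$. Put $O_i=\{r_i/4<|z-c|<2r_i\}$. If a branch $\varphi$ of a nonzero element of $V$ is real on one of the two real segments $r_1\le\pm(z-c)\le r_2$, then it has at most
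\[
CN\big(N^2+\mu(O_1)+\mu(O_2)\big)
\]
zeros on that segment.
\end{proposition}

\begin{proof}
The middle circle of the annulus $r_1<|z-c|<r_2$ has length $2\pi^2/\log(r_2/r_1)$ in the hyperbolic metric of that annulus, and at most this length in $U$. The monodromy along it is an invertible integer matrix of size $2g\le N$. By Proposition \ref{Hodge}, its eigenvalues have modulus at most $e^{\pi^2/(60N)}<2^{1/(4N)}$. By Theorem \ref{Dim} they are roots of unity.

Write $z=c\pm e^\zeta$, so that the branches of the elements of $V$ become holomorphic functions on a vertical strip. Let $e^{2\pi\ii\alpha_j}$, $1\le j\le p$, with $\alpha_j\in\R$, be the eigenvalues of the shift $\zeta\mapsto\zeta+2\pi\ii$ on $V$, repeated according to multiplicity. Define
\[
\phi_0=\varphi,\qquad\phi_j(\zeta)=\frac1{2\ii}\Big(e^{-\pi\ii\alpha_j}\phi_{j-1}(\zeta+\pi\ii)-e^{\pi\ii\alpha_j}\phi_{j-1}(\zeta-\pi\ii)\Big).
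\]
Each $\phi_j$ is a vertical translate of an element of $V$, and $\phi_p=0$ by the Cayley--Hamilton theorem. By Schwarz reflection, each $\phi_j$ is real on the real axis, where
\begin{equation}\label{Im}
\phi_j(t)=\im\big(e^{-\pi\ii\alpha_j}\phi_{j-1}(t+\pi\ii)\big).
\end{equation}

Take a rectangle $[t_1,t_2]\times[-\pi,\pi]$, with $t_1$ slightly below $\log r_1$ and $t_2$ slightly above $\log r_2$, such that no nonzero $\phi_j$ vanishes on its vertical sides. These sides correspond to circles on which $\delta\asymp r_i$. Each circle is covered by at most $C$ discs $D(a,\delta(a)/100)$ with $D(a,\delta(a)/2)\subset O_i$. By Proposition \ref{disc}, the argument of a nonzero $\phi_j$ changes along each vertical side by at most
\[
L=C\big(N^2+\mu(O_1)+\mu(O_2)\big).
\]

Let $Z_j$ be the number of zeros of $\phi_j$ in $[t_1,t_2]$, with $Z_j=0$ if $\phi_j\equiv0$. Suppose $\phi_{j-1}\not\equiv0$. On the upper side write
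\[
e^{-\pi\ii\alpha_j}\phi_{j-1}(t+\pi\ii)=\kappa(t)e^{\ii\vartheta(t)},
\]
where $\kappa$ and $\vartheta$ are real analytic and $\kappa$ may change sign. By \eqref{Im}, $\phi_j=\kappa\sin\vartheta$. Hence $|\vartheta(t_2)-\vartheta(t_1)|\le\pi(Z_j+1)$. The lower side is symmetric. The argument principle, in which zeros on the horizontal sides count one half, gives
\[
Z_{j-1}\le Z_j+1+L/\pi .
\]
Therefore $Z_0\le p(1+L/\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
At most $N$ zeros of $I''$ in $J$ belong to $\Sigma$. The others lie in at most $N+1$ compact intervals, contained in different components of $\R\setminus\Sigma$. Cover each of these intervals by finitely many steps $[x_j,x_{j+1}]$, starting from its left end, where
\[
x_{j+1}=x_j+\delta_j/100,\qquad\delta_j=\delta(x_j).
\]
Each $x_j$ is at distance at least $\delta_j/100$ from all the chosen points to its right. This gives a packing property:

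\smallskip
\noindent(P)\quad For any $z\in\C$ and $r>0$, only boundedly many $x_j$ satisfy $|x_j-z|\le Cr$ and $\delta_j\asymp r$.

\smallskip
\noindent Call $x_j$ \emph{thin} if the set $\Sigma_j=\Sigma\cap D(x_j,100\delta_j)$ has diameter at most $\delta_j/100$, and \emph{thick} otherwise.

We first show that there are at most $CN$ thick points. Order $\Sigma$ as $s_1,s_2,\dots$ so that each $s_i$ is as far as possible from its predecessors. Let $\lambda_i$ be its distance from them, with $\lambda_1=\infty$. The $\lambda_i$ do not increase, and every point of $\Sigma$ lies within distance $r$ of $\{s_i:\lambda_i\ge r\}$.

If $x_j$ is thick, take $s,s'\in\Sigma_j$ with $|s-s'|\asymp\delta_j$, and put $r=|s-s'|/4$. There are two distinct points of $\{s_i:\lambda_i\ge r\}$ within distance $r$ of $s$ and $s'$ respectively. The later of them, say $s_i$, satisfies $r\le\lambda_i\le6r$. Hence $\delta_j\asymp\lambda_i$ and $|x_j-s_i|\le C\lambda_i$. By (P), each $i$ arises from at most $C$ points $x_j$, which proves the claim.

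The thin points thus form at most $CN$ maximal runs of consecutive points. If $x_j$ is thin, then $\Sigma_j$ lies within distance $1.01\delta_j$ of $x_j$. It follows that $\Sigma_j$ is the same set $\Sigma_*$ for all points of a run. This set is invariant under conjugation. Let $c$ be the real part of one of its points. For every $x_j$ in the run, $\Sigma_*$ lies within distance $\delta_j/100$ of $c$, and so
\[
0.99\,\delta_j\le|x_j-c|\le1.01\,\delta_j .
\]
Hence the run stays on one side of $c$, and $|x_j-c|$ varies monotonically, by a factor of about $1.01$ at each step. Let $r_1\le r_2$ be its extreme values. Then $\Sigma_*\subset D(c,r_1/10)$, and the other points of $\Sigma$ satisfy $|s-c|>10r_2$.

If $\log(r_2/r_1)\ge60N$, we apply Proposition \ref{ann} to the segment between the ends of the run. Otherwise the run has at most $CN$ points. Altogether, at most $CN^2$ steps are not covered by these segments, and to each of them we apply Proposition \ref{disc} with $a=x_j$.

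A point $z$ of a disc $D(x_j,\delta_j/2)$, or of a set $O_i$ attached to the end $x_j$ of a run, satisfies $\delta(z)\asymp\delta_j$ and $|z-x_j|\le C\delta(z)$. By (P), each point of $\C$ lies in at most $C$ of these sets. Using \eqref{mass}, we conclude that the number of zeros of $I''$ in $J$ is at most
\[
N+C\big(N^2\cdot N^2+\mu(\C)\big)+CN\big(N\cdot N^2+\mu(\C)\big)\le CN^4\le Cd^8 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
A period annulus contains no equilibrium, so neither $R$ nor $\nabla H$ vanishes on it. Its orbits are ovals $\Gamma_h\subset\{H=h\}$, with $h$ in an open interval, and
\[
T(h)=\oint_{\Gamma_h}\frac{\dd x}{RH_y}.
\]
Take $A=RH$, $B=R$, $P=1$ and $d=n+2$. On $\Gamma_h$ we have $A_y-hB_y=RH_y$, so Theorem \ref{gen} applies.
\end{proof}

We close with the consequence for Abelian integrals.

\begin{corollary}\label{Abel}
Let $H$ be a real polynomial of degree at most $n+1$, and let $\omega$ be a real polynomial $1$-form of degree at most $n$, where $n\ge1$. Let $\Gamma_h\subset\{H=h\}$ be a continuous family of ovals containing no critical point of $H$. Then $\oint_{\Gamma_h}\omega$ either vanishes identically or has at most $Cn^8$ distinct zeros.
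\end{corollary}

\begin{proof}
Write $\mathrm d\omega=P\dd x\wedge\mathrm dy$, with $\deg P\le n-1$. By the Gelfand--Leray formula, the derivative of the integral is $\pm\oint_{\Gamma_h}P\dd x/H_y$. Apply Theorem \ref{gen} with $A=H$, $B=1$ and $d=n+2$, and then apply Rolle's theorem twice.
\end{proof}

\end{document}
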